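\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\Dft}{\mathcal D_{\mathrm{ft}}}
\newcommand{\et}{{\mathrm{\acute et}}}
\newcommand{\B}{{\mathrm B}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Mod $p$ cohomology of the Drinfeld tower]{Finiteness for the mod $p$ cohomology of the Drinfeld tower in every dimension}
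\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $p$-torsion \'etale cohomology of the Drinfeld tower for $\GL_d(F)$ over a finite extension of $F$. For every $d$, we show that the cohomology groups are profinite with smooth duals, and that these duals are the homology of a complex built from finitely many compact inductions of finite representations. For $d=2$ this recovers a theorem of Colmez--Dospinescu--Nizio\l. For $d>2$ it proves a derived form of the generalization they expected. We deduce that the dual of $H^1$ is finitely presented, and we obtain a uniform version of Scholze's finiteness theorem for the Lubin--Tate tower.

The main tool is a local theorem: over a $p$-adic field, restriction to a relatively compact open subset of a smooth rigid space has finite image on mod $p$ cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

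\subsection{Prologue}

For $\ell\neq p$, the compactly supported $\ell$-adic cohomology of a local Shimura variety of pro-$p$ level is a compact object in the derived category of smooth representations \cite[\S IX.3]{FS}. In the case of the Drinfeld tower the reason is simple. Each space in the tower is covered by the translates of one quasicompact open subset, and quasicompact spaces have finite $\ell$-torsion cohomology.

For $\ell=p$ the second fact is false, already for the closed disc over $\Q_p$. Nevertheless, Colmez--Dospinescu--Nizio\l\ proved a finiteness theorem for the mod $p$ cohomology of the one-dimensional Drinfeld tower. It is a main ingredient in their description of the $p$-adic cohomology of the tower for $\GL_2(\Q_p)$. The purpose of this paper is to prove a finiteness theorem of this kind in all dimensions.

\subsection{Context and finiteness}

Let $F/\Q_p$ be a finite extension with uniformizer $\varpi$, let $d\geq2$, and let $D$ be the central division algebra over $F$ of invariant $1/d$. Put $D_0=\cO_D^\times$ and $D_n=1+\mathfrak m_D^n$ for $n\geq 1$. Let $\mathcal M_n$ be the space of level $D_n$ in the Drinfeld tower. Its quotient by the central element $\varpi\in\GL_d(F)$ descends to a rigid space $X_n$ over $F$ \cite[Ch.~3]{RZ}. This is a finite \'etale cover of Drinfeld's space $\Omega\subset\mathbf P^{d-1}_F$, and it carries a compatible continuous action of
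\[
G_d=\GL_d(F)/\varpi^{\Z}.
\]
Fix $\Lambda=\Z/p^m$ and a finite extension $K/F$.

\begin{thm}[{Colmez--Dospinescu--Nizio\l, \cite[Th.~0.5]{CDN23}}]\label{thm:CDN}
If $d=2$, then each $H^i(X_{n,K},\Lambda)$ is profinite, and its Pontryagin dual is a smooth, finitely presented representation of $G_2$.
\end{thm}

The proof uses an equivariant semistable model of $X_n$, the Bloch--Kato--Hyodo filtration on nearby cycles, and Shotton's theorem \cite{Sho} that finitely presented smooth representations of $G_2$ form an abelian category. In \cite[Rem.~0.6(ii)]{CDN23} the authors expect a statement of this kind for $d>2$, and they point out that the first and third ingredients are then unavailable.

In higher dimension, the $p$-torsion and integral cohomology of $\Omega$ itself is well understood \cite{CDN21,CDHN,PY}. There are also finiteness results for other cohomology theories. Dospinescu--Nizio\l\ \cite{DN} prove that the compactly supported de Rham and Hyodo--Kato cohomologies of the coverings are admissible. Li--Su--Wu \cite{LSW} prove that the compactly supported coherent cohomology of Drinfeld spaces is of compact presentation as a locally analytic representation. We know of no earlier analogue of Theorem \ref{thm:CDN} for the coverings when $d>2$.

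The finiteness condition that we shall prove is the following.

\begin{defn}\label{def:ft}
Let $G$ be a $p$-adic Lie group, and let $\D(G)$ be the derived category of smooth representations of $G$ on $\Lambda$-modules. Let $\Dft(G)$ be the thick subcategory generated by the compact inductions $\ind_H^G\tau$, where $H\subset G$ is compact open and $\tau$ is a finite smooth representation of $H$. Its objects are the complexes \emph{of finite type}.
\end{defn}

\begin{thm}\label{thm:drinfeld}
Let $d\geq2$, $n\geq0$, $F$ and $K$ be arbitrary.
\begin{enumerate}
\item Each $H^i(X_{n,K},\Lambda)$ is profinite, and its Pontryagin dual is a smooth representation of $G_d$.
\item There is a natural complex $P\in\Dft(G_d)$ with $H_i(P)=H^i(X_{n,K},\Lambda)^\vee$ for all $i$.
\item The complex $R\Gamma_c(X_{n,K},\Lambda)$ lies in $\Dft(G_d)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:fp}
For every $d$, the representation $H^1(X_{n,K},\Lambda)^\vee$ is finitely presented. For $d=2$ the same holds in all degrees.
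\end{cor}

Thus the profiniteness and smoothness in Theorem \ref{thm:CDN} hold for all $d$, and the finite presentation holds at the level of complexes. We do \emph{not} prove that the individual representations $H^i(X_{n,K},\Lambda)^\vee$ are finitely presented when $d\geq3$ and $i\geq2$. For $d=2$, the passage from the complex to its homology is provided by Shotton's theorem.

Theorem \ref{thm:drinfeld} is a special case of Theorem \ref{thm:main}, which applies to every proper cocompact action of a $p$-adic Lie group on a smooth partially proper rigid space over $K$, and to every equivariant local system.

\subsection{The local finiteness theorem}

We use no integral models. They are replaced by the following result. For quasicompact open subsets $U,V$ of a partially proper space, we write $U\Subset V$ if $V$ contains the closure of $U$.

\begin{thm}\label{thm:local}
Let $X$ be a smooth partially proper rigid space over a finite extension $K$ of $\Q_p$, and let $\LL$ be a local system of finite $\Lambda$-modules on $X$. If $U\Subset V$, then $H^i(V,\LL)\to H^i(U,\LL)$ has finite image for all $i$.
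\end{thm}

The proof starts from Scholze's theorem \cite{Sch13} that restriction has almost finitely generated image on the geometric cohomology of $\cO^+/p$ in a toric chart. We show that the Galois cohomology of an almost finitely generated module is finite up to an arbitrarily small shift of valuations. We then use an Artin--Schreier complex whose cohomology is unchanged by such shifts. For rational coefficients, related arithmetic finiteness and duality theorems are due to Kedlaya--Liu \cite{KL} and Li \cite{Li}.

Here is how Theorem \ref{thm:drinfeld} follows. Cover $X_{n,K}$ by the translates of a quasicompact open subset. The \v Cech complex is built from finitely many compact inductions, but the inducing representations are infinite. Now shrink the cover slightly. This does not change the cohomology of the \v Cech complex. By Theorem \ref{thm:local}, it induces on each building block a map that factors through an object of finite type. After finitely many shrinkings, the identity of the whole complex therefore factors through an object of finite type. This is a version of the Cartan--Serre--Kiehl argument, whose mod $p$ form is due to Scholze \cite{Sch13,Sch18}.

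\subsection{An application to representation theory}

Let $C$ be the completed algebraic closure of $F$. To a smooth $\F_p$-representation $\pi$ of $\GL_d(F)$, Scholze \cite{Sch18} attaches a $D^\times$-equivariant sheaf $\mathcal F_\pi$ on $\mathbf P^{d-1}_C$. He proves that if $\pi$ is admissible, then the cohomology groups $\cJ^i(\pi)$ of
\[
\cJ(\pi)=R\Gamma(\mathbf P_C^{d-1},\mathcal F_\pi)
\]
are admissible representations of $D^\times$. The complex $P$ controls this construction for all $\pi$ at once, and this gives a uniform bound.

\begin{thm}\label{thm:uniform}
Fix $n,i\geq0$ and a torsion-free open pro-$p$ subgroup $H\subset G_d$. There is a constant $c$ such that every admissible $\F_p$-representation $\pi$ of $G_d$ satisfies
\[
\dim H^i(D_n,\cJ(\pi))\leq c\sum_j\dim H^j(H,\pi).
\]
In particular, if $\cJ^j(\pi)=0$ for $j<i$, then the right-hand side bounds $\dim\cJ^i(\pi)^{D_n}$.
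\end{thm}

\subsection{A word on notation}

Rigid spaces are regarded as adic spaces. Partially proper is meant in Kiehl's sense, and includes separated. Cohomology is \'etale unless the sheaf lives on the pro-\'etale site of \cite{Sch13}. All $p$-adic Lie groups are second countable. We write $(-)^\vee$ for the Pontryagin dual and $H_i$ for $H^{-i}$.

\section{Geometric preparations}

In this section we prove Theorem \ref{thm:local}. Throughout, $K$ is a finite extension of $\Q_p$ with completed algebraic closure $C$.

\subsection{Tame systems}

Let $I$ be a densely and totally ordered set with more than one element. A \emph{system} is a family $(A_r)_{r\in I}$ with compatible transition maps $A_r\to A_t$ for $r<t$. The following terminology is adapted from the theory of persistence modules \cite{CSGO}.

\begin{defn}
A system of abelian groups is \emph{tame} if all its transition maps have finite image. If $\cC$ is a thick subcategory of a triangulated category $\mathcal T$, a system in $\mathcal T$ is \emph{$\cC$-tame} if each of its transition maps factors through an object of $\cC$.
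\end{defn}

\begin{lem}\label{lem:tame}
\begin{enumerate}
\item Let $A'\to A\to A''$ be an exact sequence of systems of abelian groups. If $A'$ and $A''$ are tame, so is $A$. In particular, a system of first quadrant spectral sequences with tame $E_2$-terms has tame abutment.
\item Let $A'\to A\to A''\to$ be a system of exact triangles. If $A'$ and $A''$ are $\cC$-tame, so is $A$.
\item If a $\cC$-tame system has invertible transition maps, its terms lie in $\cC$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $r<t$, choose $r<s<t$. For (1), a subgroup of finite index in $A_r$ maps to zero in $A''_s$. Its image in $A_s$ comes from $A'_s$, so its image in $A_t$ is finite.

For (2), recall that a map factors through $\cC$ exactly when it vanishes in the Verdier quotient $\mathcal T/\cC$. There $A_r\to A_s$ factors through $A_s'$, and $A'_s\to A'_t$ is zero. For (3), each term is a retract of an object of $\cC$.
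\end{proof}

The proof of (1) uses only that $A''_r\to A''_s$ and $A'_s\to A'_t$ have finite image. We refer to this form of it as the \emph{two-step argument}.

\subsection{Galois cohomology of almost finitely generated modules}

Normalize the valuation of $C$ by $v(p)=1$, and that of $C^\flat$ by $v(x)=v(x^\sharp)$. Let $E\subset C$ be the completion of $\Q_p(\mu_{p^\infty})$. In this subsection $L$ is either $E$ or $C$. Accordingly, $\Delta$ is an open subgroup of $\Gal(\Q_p(\mu_{p^\infty})/\Q_p)=\Z_p^\times$ or of $\Gal(\overline\Q_p/\Q_p)$. A \emph{$\Delta$-module} is an $\cO_L/p$-module with a semilinear action of $\Delta$ with open stabilizers.

For $c\in\Z[1/p]$ let $I_c=\{x\in L^\flat:v(x)\geq c\}$. This is a principal fractional ideal, and $I_0/I_1=\cO_L/p$. For a $\Delta$-module $M$ put
\[
M(c)=(I_c/I_{c+1})\otimes_{\cO_L/p}M .
\]
This is exact in $M$. For $c>c'$ there is a natural map $M(c)\to M(c')$. After choosing generators, it is multiplication by an element of valuation $c-c'$. We call $M$ \emph{$\Delta$-tame} if, for every $i$, the system $H^i(\Delta,M(c))$ indexed by decreasing $c$ is tame.

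Extensions of $\Delta$-tame modules are $\Delta$-tame. Moreover, $M$ is $\Delta$-tame as soon as it is $\Delta'$-tame for some open normal subgroup $\Delta'$. This follows from the Hochschild--Serre spectral sequence, since finite modules over finite groups have finite cohomology.

Recall that $M$ is \emph{almost finitely generated} if for every $\epsilon$ in the maximal ideal of $\cO_L$ some finitely generated submodule contains $\epsilon M$. This property passes to subquotients \cite[\S2]{Sch13}.

\begin{prop}\label{prop:galois}
Every almost finitely generated $\Delta$-module is $\Delta$-tame.
\end{prop}

\begin{proof}
\emph{Step 1: d\'evissage.} Let $B=\cO_L/b$, where $b$ divides $p$, and suppose that $B$ is $\Delta$-tame for every $\Delta$. We claim that the proposition then holds for all $\Delta$-modules killed by $b$.

Shrinking $\Delta$, we may assume that it has finite $p$-cohomological dimension. The module $B\otimes_{\F_p}\tau$ is $\Delta$-tame for every finite representation $\tau$, because an open normal subgroup acts trivially on $\tau$. We show by descending induction on $i$ that the system $H^i(\Delta,M(c))$ is tame for every almost finitely generated $M$ killed by $b$.

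If $M$ is finitely generated, there is an exact sequence
\[
0\to N\to B\otimes\tau\to M\to0
\]
with $\tau$ finite and $N$ almost finitely generated. The claim for $M$ in degree $i$ follows from the claim for $N$ in degree $i+1$.

In general, let $c>c''>c'$. Choose a finitely generated submodule $M'\subset M$ such that elements of valuation $c-c''$ kill $M/M'$. Since $\Delta$-orbits are finite, we may take $M'$ to be $\Delta$-stable. Then $M(c)\to M(c')$ factors through $M'(c'')\to M'(c')$, so it has finite image on $H^i$.

\emph{Step 2: the case $L=E$.} Filtering by powers of $\zeta_p-1$ and using Step 1, we need only treat
\[
B=\cO_E/(\zeta_p-1)=\F_p[S],\qquad S=\mu_{p^\infty}/\mu_p .
\]
Fix $c>c'$. We first show that $B(c)\to B(c')$ has finite image on each cohomology group of $\Delta'=1+p^k\Z_p$, for all large $k$.

Choose generators of $B(c)$ and $B(c')$. The map becomes multiplication by $\beta(\zeta-1)$, where $\beta\in B$ and $\zeta\in S$ has sufficiently large order. Take $k\geq2$ so large that $\Delta'$ fixes both generators, $\beta$ and $\zeta$. It suffices to treat the endomorphism $\zeta-1$ of the permutation module $\F_p[S]$.

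For all $s$ outside a finite subgroup $S_0\ni\zeta$ of $S$, there is $\gamma\in\Delta'$ with $\zeta s=\gamma(s)$. As $\Delta'$ is abelian, multiplication by $\zeta$ agrees with $\gamma$ on the whole orbit $\Delta's$. Hence it acts trivially on $H^*(\Delta',\F_p[\Delta's])$. Cohomology commutes with direct sums, so the image of $\zeta-1$ on $H^i(\Delta',B)$ lies in the finite group $H^i(\Delta',\F_p[S_0])$.

Now let $\Delta$ be arbitrary and let $c>c''>c'$. Choose $\Delta'\subset\Delta$ as above for both $B(c)\to B(c'')$ and $B(c'')\to B(c')$. Since $\Delta'\cong\Z_p$, there are exact sequences
\[
H^i(\Delta/\Delta',H^0(\Delta',-))\to H^i(\Delta,-)\to H^{i-1}(\Delta/\Delta',H^1(\Delta',-)).
\]
By the two-step argument, $B$ is $\Delta$-tame.

\emph{Step 3: the case $L=C$.} By Step 1 it suffices to treat $\cO_C/p$. Write $\Delta=\Gal(\overline\Q_p/K')$, and let $N\subset\Delta$ be the kernel of the cyclotomic character. Put $M^j=H^j(N,\cO_C/p)$. This is a $\Delta/N$-module over $\cO_E/p$.

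We use almost purity for fields, which goes back to Tate \cite[\S3.2]{Tat}; see also \cite{Sch12}. It says that $M^j$ is almost zero for $j>0$, that $M^0$ is almost isomorphic to $\cO_{K'E}/p$, and that $\cO_{K'E}$ is almost finitely generated over $\cO_E$. By Step 2, every $M^j$ is $\Delta/N$-tame. Since $I_c$ has a generator in $E^\flat$, we have $H^j(N,(\cO_C/p)(c))=M^j(c)$. The Hochschild--Serre spectral sequence finishes the proof.
\end{proof}

\subsection{Relatively compact open subsets}

Let $X$ be smooth and partially proper over $K$. Its Berkovich space $X^\B$ is locally compact and Hausdorff, and each of its points has a basis of affinoid neighbourhoods \cite{Ber}, \cite[\S8]{Hub}. A quasicompact open $V\subset X$ gives a compact subset $V^\B$. We call $V$ a \emph{neighbourhood} of $x\in X^\B$ if $x$ lies in the interior of $V^\B$, or equivalently if $V$ contains the closure of $x$ in $X$. Then $U\Subset V$ means that $V$ is a neighbourhood of every point of $U^\B$.

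The relation $\Subset$ is compatible with finite unions and intersections. Every quasicompact $U$ satisfies $U\Subset V$ for some $V$, and whenever $U\Subset V$ there is $W$ with $U\Subset W\Subset V$.

We need two results of Scholze. A \emph{toric chart} on an affinoid is a map to a torus $\mathbb T^e$ which is a composite of rational embeddings and finite \'etale maps.

\begin{prop}[{\cite[Lemmas 5.2 and 5.6]{Sch13}}]\label{prop:scholze}
\begin{enumerate}
\item The closure of a point in a smooth affinoid is contained in a rational subset that admits a toric chart.
\item Let $W$ be an affinoid over $C$ with a toric chart, let $W'\subset W$ be a relatively compact rational subset, and let $\LL$ be an $\F_p$-local system on $W$. Then the image of
\[
H^j(W,\LL\otimes\cO^+/p)\to H^j(W',\LL\otimes\cO^+/p)
\]
is an almost finitely generated $\cO_C$-module.
\end{enumerate}
\end{prop}

\begin{lem}\label{lem:point}
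Let $\LL$ be an $\F_p$-local system on $X$, and let $V$ be a neighbourhood of $x\in X^\B$. There is a neighbourhood $W\subset V$ of $x$ such that $H^i(V,\LL)\to H^i(W,\LL)$ has finite image for all $i$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:scholze}(1), we may assume that $V$ is affinoid with a toric chart. Choose a neighbourhood $W_0\Subset V$ of $x$ defined by finitely many inequalities $|f|\leq\rho$ or $|f|\geq\rho$, with $f\in\cO(V)$ and $\rho\in p^{\Q}$, all of them strict at $x$. Moving the radii slightly, we obtain rational neighbourhoods $W_r$ of $x$, for $r\in\Z[1/p]\cap[0,2]$, with $W_t\Subset W_r$ for $r<t$.

Let $\widehat\cO^\flat$ be the tilted structure sheaf on the pro-\'etale site of $V$. For $c\in\Z[1/p]$, let $\cI^c\subset\widehat\cO^\flat$ be the subsheaf of sections $f$ with $|f^\sharp|\leq|p|^c$ everywhere. After base change to $C$ it is $I_c\widehat\cO^{\flat+}$. When $b-a$ is a positive integer, put
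\[
\cG_{a,b}=\LL\otimes\cI^a/\cI^b .
\]
We claim that
\begin{equation}\label{eq:claim}
\text{the system }\ r\mapsto H^i(W_r,\cG_{a-r,b-r})\ \text{ is tame.}
\end{equation}

Filtering by the sheaves $\cG_{c-r,c+1-r}$ for $c=a,\dots,b-1$, we may assume $b=a+1$. Over a finite extension of $K$ whose Galois group fixes a generator of $I_c/I_{c+1}$, the sheaf $\cG_{c,c+1}$ is isomorphic to $\LL\otimes\cO^+/p$. This sheaf comes from the \'etale site, so its pro-\'etale and \'etale cohomology agree \cite[Cor.~3.17]{Sch13}. Passing to the limit over finite extensions of $K$ gives spectral sequences
\[
H^i(K,M^j_r(a-r))\Rightarrow H^{i+j}(W_r,\cG_{a-r,a+1-r}),\qquad M_r^j=H^j(W_{r,C},\LL\otimes\cO^+/p),
\]
which are functorial in $r$. For $r<t$, the image $N$ of $M^j_r\to M^j_t$ is almost finitely generated by Proposition \ref{prop:scholze}(2). The transition map on $E_2$-terms factors through
\[
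H^i(K,N(a-r))\to H^i(K,N(a-t)),
\]
which has finite image by Proposition \ref{prop:galois}. This proves \eqref{eq:claim}.

Next we use the Artin--Schreier sequence
\[
0\to\F_p\to\widehat\cO^\flat\xrightarrow{\varphi-1}\widehat\cO^\flat\to0,
\]
which is exact on the pro-\'etale site \cite[proof of Thm.~5.1]{Sch13}. For $b>0$, the map $\varphi-1$ is bijective on $\cI^b$, with inverse $-\sum_{j\geq0}\varphi^j$. For $k\geq0$ we have $(\varphi-1)^{-1}(\cI^{-pk})=\cI^{-k}$, because $|f^p-f|=|f|^p$ wherever $|f|>1$. Hence for $k=0,1,2$ there are exact sequences
\[
0\to\LL\to\cG_{-k,3-k}\xrightarrow{\varphi-1}\cG_{-pk,3-k}\to0 .
\]
Each maps to the next, by the identity on $\LL$. We obtain compatible exact sequences
\[
H^{i-1}(W_k,\cG_{-pk,3-k})\to H^i(W_k,\LL)\to H^i(W_k,\cG_{-k,3-k}).
\]
On each outer term, the map from $k$ to $k+1$ factors through a map of the form
\[
H^*(W_k,\cG_{a,b})\to H^*(W_{k+1},\cG_{a-1,b-1}),
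\]
so it has finite image by \eqref{eq:claim}. By the two-step argument, $H^i(W_0,\LL)\to H^i(W_2,\LL)$ has finite image. Take $W=W_2$.
\end{proof}

To pass from points to compact subsets we use Wilder's classical Mayer--Vietoris argument, as in \cite[\S II.17]{Bre}.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Filter $\LL$ by the subsheaves $p^j\LL$ and insert intermediate open subsets between $U$ and $V$. By the two-step argument, we may assume $p\LL=0$. We omit $\LL$ from the notation and use induction on $i$, the case $i<0$ being trivial.

Fix $V$. Call a quasicompact open $U$ \emph{good} if there is $U^+$ with $U\Subset U^+\subset V$ such that $H^i(V)\to H^i(U^+)$ has finite image. By Lemma \ref{lem:point}, every interior point of $V^\B$ has a good neighbourhood. By compactness, it remains to show that the union of two good subsets $U_1,U_2$ is good.

Choose $U_k\Subset U_k'\Subset U_k^+$ for $k=1,2$. The classes in $H^i(V)$ that vanish on both $U_1^+$ and $U_2^+$ form a subgroup of finite index. By Mayer--Vietoris, their restrictions to $U_1^+\cup U_2^+$ come from $H^{i-1}(U_1^+\cap U_2^+)$. Their restrictions to $U_1'\cup U_2'$ therefore come from the image of
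\[
H^{i-1}(U_1^+\cap U_2^+)\to H^{i-1}(U_1'\cap U_2').
\]
This image is finite by induction. Since $U_1\cup U_2\Subset U_1'\cup U_2'$, the union is good.
\end{proof}

\section{Representation-theoretic preparations}

In this section $G$ is a $p$-adic Lie group.

\subsection{Complexes of finite type}

A smooth representation $V$ is \emph{finitely presented} if it is the cokernel of a map between finite direct sums of representations $\ind_H^G\tau$ as in Definition \ref{def:ft}. Equivalently, $\Hom_G(V,-)$ commutes with filtered colimits of smooth representations.

\begin{lem}\label{lem:fp}
Let $P\in\Dft(G)$, and suppose that $H_j(P)\in\Dft(G)$ for all $j<i$. Then $H_i(P)$ is finitely presented.
\end{lem}

\begin{proof}
For $Q\in\Dft(G)$, the functors $\Ext^j_G(Q,-)$ commute with filtered colimits of smooth representations. Indeed, this property is stable under cones and retracts, and it holds for $\Ext^j_G(\ind_H^G\tau,-)=\Ext^j_H(\tau,-)$.

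Let $Q$ be the truncation of $P$ to homological degrees $\geq i$. By hypothesis $Q$ is of finite type. Since $\Hom_G(H_i(P),\pi)=\Ext^i_G(Q,\pi)$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:bound}
Let $\Lambda=\F_p$, let $P\in\Dft(G)$, and let $H\subset G$ be an open pro-$p$ subgroup. For every $i$ there is a constant $c$ such that
\[
\dim\Ext_G^i(P,\pi)\leq c\sum_j\dim H^j(H,\pi)
\]
for all smooth representations $\pi$.
\end{lem}

\begin{proof}
The assertion for all $i$ is stable under shifts, cones and retracts, so we may assume $P=\ind_{H_1}^G\tau$. Choose an open normal subgroup $H'$ of $H_1$ that lies in $H$ and acts trivially on $\tau$. Since $H$ is pro-$p$, the module $\F_p[H/H']$ is a successive extension of trivial representations. Shapiro's lemma then gives
\[
\dim H^j(H',\pi)\leq[H:H']\dim H^j(H,\pi).
\]
Now use the spectral sequence $H^a(H_1/H',\tau^\vee\otimes H^j(H',\pi))\Rightarrow\Ext_G^{a+j}(P,\pi)$.
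\end{proof}

\subsection{Augmented modules}

The Pontryagin dual of an infinite smooth representation need not be smooth, so we need a larger category. Let
\[
R=\Lambda[G]\otimes_{\Lambda[H]}\Lambda[[H]]
\]
be the augmented Iwasawa algebra \cite{Koh,Sho}. It is independent of the compact open subgroup $H$. An $R$-module is a $\Lambda[G]$-module with actions of the rings $\Lambda[[H]]$ that extend the action of $H$ and are compatible with restriction and conjugation. Smooth representations are $R$-modules. Restriction from $R$ to $\Lambda[[H]]$ has an exact left adjoint $\Lambda[G]\otimes_{\Lambda[H]}-$, which we again denote by $\ind_H^G$.

The following comparison is standard, and we include the short proof.

\begin{lem}\label{lem:aug}
For $Q\in\Dft(G)$ and $\pi\in\D^+(G)$, the map $R\Hom_G(Q,\pi)\to R\Hom_R(Q,\pi)$ is an isomorphism. Consequently $\Dft(G)$ is equivalent to a thick subcategory of $\D(R)$.
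\end{lem}

\begin{proof}
It suffices to take $Q=\ind_H^G\tau$. By adjunction we may assume $G=H$ and $Q=\tau$. We must then show that $\Ext^i_{\Lambda[[H]]}(\tau,\pi)=0$ for $i>0$ when $\pi$ is an injective smooth representation.

The ring $\Lambda[[H]]$ is noetherian \cite{Laz}, so it is enough to see that $\Hom(-,\pi)$ is exact on finitely generated modules. Let $N\subset M$ be finitely generated. A map $N\to\pi$ is continuous, so it kills $N\cap M'$ for some open submodule $M'\subset M$. By injectivity it extends to the finite module $M/M'$.

Thus $\Dft(G)\to\D(R)$ is fully faithful. Its essential image is thick because $\Dft(G)$ is idempotent complete.
\end{proof}

\section{Finiteness and applications}

\subsection{The main result}

Let $X$ be a smooth partially proper rigid space over a finite extension $K$ of $\Q_p$. Let a $p$-adic Lie group $G$ act continuously on $X$ over $K$, in the sense of \cite[Def.~2.1]{Sch18}. Then every quasicompact open subset has an open stabilizer. We call the action \emph{proper} if $\{g\in G:gW\cap W\neq\emptyset\}$ is compact for every quasicompact open $W$. We call it \emph{cocompact} if $X=GW$ for some such $W$.

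We use the equivariant site $(X/G)_\et$ of \cite[\S2]{Sch18}. Pullback to $X_\et$ is exact and conservative. If a compact open subgroup $H$ stabilizes a quasicompact open $W$, then $(W/H)_\et$ is a slice of $(X/G)_\et$, and
\begin{equation}\label{eq:limit}
H^i(W,\mathcal F)=\varinjlim_{H'\subset H}H^i((W/H')_\et,\mathcal F)
\end{equation}
for every abelian sheaf $\mathcal F$ on $(X/G)_\et$, where $H'$ runs over open subgroups \cite[2.8, 2.9 and 2.11]{Sch18}.

An \emph{equivariant local system} is a sheaf on $(X/G)_\et$ whose pullback to $X_\et$ is a local system of finite $\Lambda$-modules. A smooth representation $\pi$ of $G$ also defines a sheaf on $(X/G)_\et$, denoted again by $\pi$, whose pullback to $X_\et$ is constant.

\begin{thm}\label{thm:main}
Suppose that the action is proper and cocompact, and let $\LL$ be an equivariant local system.
\begin{enumerate}
\item We have $H^i(X,\LL)=\varprojlim_WH^i(W,\LL)$, where $W$ runs over the quasicompact open subsets. This group is profinite, and its dual is a smooth representation of $G$.
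\item There is a natural complex $P\in\Dft(G)$ with $H_i(P)=H^i(X,\LL)^\vee$ for all $i$.
\item The complex $R\Gamma_c(X,\LL)$ lies in $\Dft(G)$.
\item If $\Lambda=\F_p$, there is a natural isomorphism
\[
R\Gamma((X/G)_\et,\LL\otimes\pi)\cong R\Hom_G(P,\pi)\qquad(\pi\in\D^+(G)).
\]
\end{enumerate}
\end{thm}

We first set up the complexes used in the proof. Choose an injective resolution $\LL\to\mathcal E^\bullet$ by sheaves of $\Lambda$-modules on $(X/G)_\et$. For $W\subset X$ quasicompact open, put
\[
A(W)=\Gamma(W,\mathcal E^\bullet|_{X_\et}).
\]
By \eqref{eq:limit}, the sheaves $\mathcal E^j$ have no higher cohomology on $W$. Hence $A(W)$ computes $R\Gamma(W,\LL)$, and it is a complex of smooth representations of the stabilizer of $W$. Its cohomology vanishes in degrees greater than $2\dim X+2$ \cite[Thm.~4.2.6]{Ber}. Define
\[
P=\varinjlim_WA(W)^\vee .
\]
For each compact open subgroup $H$, the $H$-stable $W$ are cofinal. Therefore $P$ is a complex of $R$-modules.

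Fix a compact open subgroup $H$, and let $I=\Q\cap[0,1]$. Choose $H$-stable quasicompact opens $U_r$ for $r\in I$, with
\[
GU_1=X,\qquad U_t\Subset U_r\quad(r<t).
\]
Such a family can be constructed one member at a time: if $U\Subset W\Subset V$ and $U,V$ are $H$-stable, then $HW$ is quasicompact and $U\Subset HW\Subset V$.

For a nonempty finite subset $\sigma\subset G/H$, put
\[
U_{\sigma,r}=\bigcap_{gH\in\sigma}gU_r .
\]
Let $\Sigma$ be the simplicial complex of those $\sigma$ with $U_{\sigma,0}\neq\emptyset$. By properness, each quasicompact open subset meets $gU_0$ for only finitely many cosets $gH$. Hence $\Sigma$ is locally finite and finite dimensional, it has finitely many $G$-orbits of simplices, and the stabilizers $G_\sigma$ are compact and open. Let $A_{\sigma,r}$ be the twist of $A(U_{\sigma,r})$ by the orientation character of $G_\sigma$.

\begin{lem}\label{lem:pieces}
Let $\cC_\sigma\subset\D(G_\sigma)$ be the subcategory of bounded complexes with finite cohomology. Then the system $(A_{\sigma,r})_{r\in I}$ is $\cC_\sigma$-tame.
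\end{lem}

\begin{proof}
For $r<t$ we have $U_{\sigma,t}\Subset U_{\sigma,r}$. By Theorem \ref{thm:local}, the map $H^j(A_{\sigma,r})\to H^j(A_{\sigma,t})$ factors through a finite representation, namely its image. The cohomology of $A_{\sigma,r}$ lies in a range of degrees independent of $r$. So it suffices to apply Lemma \ref{lem:tame}(2) to finitely many truncation triangles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Exhaust $X$ by $H$-stable quasicompact opens $W_0\Subset W_1\Subset\cdots$. By Theorem \ref{thm:local}, the image $N_k$ of $H^i(W_{k+1},\LL)\to H^i(W_k,\LL)$ is a finite smooth representation of $H$. So the Mittag-Leffler condition holds in every degree, and
\[
H^i(X,\LL)=\varprojlim_kH^i(W_k,\LL)=\varprojlim_kN_k .
\]
This group is profinite, and its dual $\varinjlim_kN_k^\vee$ is smooth. We also see that
\[
H^i(X,\LL)^\vee=\varinjlim_kH^i(W_k,\LL)^\vee=H_i(P).
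\]

(2) Form the dual alternating \v Cech complex
\[
P_r=\Tot\bigoplus_{\sigma\in\Sigma}A_{\sigma,r}^\vee .
\]
It is a complex of $R$-modules, with a natural map to $P$. For a finite set $S\subset G/H$, the subcomplex on the simplices $\sigma\subset S$ is quasi-isomorphic to $A(\bigcup_{gH\in S}gU_r)^\vee$, by \v Cech descent. Taking the colimit over $S$ shows that $P_r\to P$ is a quasi-isomorphism. Hence so are the maps $P_t\to P_r$ for $r<t$.

Filter $P_r$ by the dimension of $\sigma$. This filtration is finite and compatible with the transition maps. Its graded pieces are finite direct sums of shifts of the complexes
\[
\ind_{G_\sigma}^G(A_{\sigma,r}^\vee).
\]
The functor $A\mapsto\ind_{G_\sigma}^G(A^\vee)$ carries $\cC_\sigma$ into $\Dft(G)$, which is thick in $\D(R)$ by Lemma \ref{lem:aug}. By Lemmas \ref{lem:pieces} and \ref{lem:tame}(2), the system $(P_r)$, indexed by $I$ with the opposite order, is $\Dft(G)$-tame. Lemma \ref{lem:tame}(3) now gives $P\in\Dft(G)$.

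(3) Let $Q_r=\Tot\bigoplus_{\sigma}A_{\sigma,r}$ be the finitely supported \v Cech complex. It is a complex of smooth representations of $G$. We check that it computes $R\Gamma_c(X,\LL)$.

For a finite set $S\subset G/H$, let $Z_S$ be the complement of $\bigcup_{gH\notin S}gU_r$. The sets $Z_S$ are cofinal among the quasicompact closed subsets of $X$. Since $X$ is partially proper,
\[
R\Gamma_c(X,\LL)=\varinjlim_SR\Gamma_{Z_S}(X,\LL).
\]
Compare the \v Cech complexes of $X$ and $X\setminus Z_S$. This identifies $R\Gamma_{Z_S}(X,\LL)$ with the subcomplex on the finitely many simplices that meet $S$. The union of these subcomplexes is $Q_r$.

These identifications are compatible with the maps $Q_r\to Q_t$, which are therefore quasi-isomorphisms. We conclude as in (2), using the graded pieces $\ind_{G_\sigma}^GA_{\sigma,r}$.

(4) Represent $\pi$ by a bounded below complex of injective smooth representations. Let $j_\sigma:G\times^{G_\sigma}U_{\sigma,r}\to X$ be the natural map. The constant sheaf on $(X/G)_\et$ has a finite resolution by oriented chains, whose terms are finite sums of the sheaves $j_{\sigma!}(\mathrm{or}_\sigma)$. Exactness can be checked on stalks on $X_\et$, where one finds the chain complex of a simplex.

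The terms of $\mathcal E^\bullet\otimes\pi$, twisted by $\mathrm{or}_\sigma$, are acyclic on $(U_{\sigma,r}/G_\sigma)_\et$. Indeed, they are acyclic on $U_{\sigma,r}$. Their sections there are the tensor products of a smooth representation of $G_\sigma$ with an injective one, so they are $G_\sigma$-acyclic. It follows that, for every $r$, the complex
\[
\Phi_r=\Tot\Bigl(\prod_{\sigma}A_{\sigma,r}\otimes\pi\Bigr)^G
\]
computes $R\Gamma((X/G)_\et,\LL\otimes\pi)$.

Choose an injective resolution $\pi\to J$ by $R$-modules. The evaluation pairing defines a map $\Phi_r\to\Hom_R(P_r,J)$. Let $T_r$ be its cone. The transition maps of the system $(T_r)$ are quasi-isomorphisms. Each $T_r$ has a finite filtration whose graded pieces are finite sums of shifts of $\Theta_\sigma(A_{\sigma,r})$, where
\[
\Theta_\sigma(A)=\operatorname{Cone}\bigl((A\otimes\pi)^{G_\sigma}\to\Hom_{\F_p[[G_\sigma]]}(A^\vee,J)\bigr).
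\]
This defines an exact functor on $\D^+(G_\sigma)$. It vanishes on $\cC_\sigma$, by Lemma \ref{lem:aug} applied to $G_\sigma$.

By Lemma \ref{lem:pieces}, the system $\Theta_\sigma(A_{\sigma,r})$ has zero transition maps in the derived category. Lemma \ref{lem:tame} with $\cC=0$ shows that $T_r$ is acyclic. Finally, $\Hom_R(P_r,J)$ computes $R\Hom_G(P,\pi)$, by (2) and Lemma \ref{lem:aug}.
\end{proof}

\subsection{The case of the Drinfeld tower}

We return to the notation of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:drinfeld}]
The space $\Omega$ is smooth and partially proper. It has an equivariant reduction map to the Bruhat--Tits building of $\mathrm{PGL}_d(F)$, and the preimages of the closed chambers form an affinoid cover of $\Omega$. The group $G_d$ acts properly on the building and transitively on its chambers. Hence its action on $\Omega$ is proper and cocompact.

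All these properties pass to the finite \'etale cover $X_{n,K}$. We may therefore apply Theorem \ref{thm:main} with $\LL=\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fp}]
Every finite smooth representation of $G_d$ is of finite type. To see this, tensor it with the oriented chain complex of the building, which is contractible and has compact open simplex stabilizers in $G_d$.

The space $X_{n,K}$ has finitely many connected components, so $H_0(P)$ is finite. By Lemma \ref{lem:fp}, $H_1(P)$ is finitely presented.

For $d=2$, finitely presented smooth representations are stable under kernels, cokernels and extensions \cite{Sho}. So every homology group of an object of $\Dft(G_2)$ is finitely presented.
\end{proof}

\subsection{A uniform bound for Scholze's functor}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Take $\Lambda=\F_p$ and $K=F$, and let $P\in\Dft(G_d)$ be the complex attached to $X_n$.

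The isomorphism between the Lubin--Tate and Drinfeld towers, due to Faltings, Fargues and Scholze--Weinstein \cite{SW}, gives an equivalence
\[
(\mathbf P^{d-1}_C/D^\times)_\et\cong(\Omega_C/\GL_d(F))_\et .
\]
We normalize the actions so that the isomorphism of towers is equivariant. Then $\mathcal F_\pi$ corresponds to the sheaf defined by $\pi$; see \cite[\S6]{Sch18}, and \cite[\S1.2]{HM} for the resulting description of $\cJ$. Passing to level $D_n$ and dividing by the free action of $\varpi^\Z$, we get
\[
V^i:=H^i((X_{n,C}/G_d)_\et,\pi)\cong H^i(D_n,\cJ(\pi)).
\]
The representations $\cJ^j(\pi)$ are admissible \cite[Thm.~1.1]{Sch18}, so $V^i$ is finite dimensional.

The \v Cech resolution in the proof of Theorem \ref{thm:main}(4) involves only finitely many quasicompact spaces. The geometric cohomology of each of them is the colimit of its cohomology over the finite extensions $K'$ of $F$. Hence
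\[
V^i=\varinjlim_{K'}H^i((X_{n,K'}/G_d)_\et,\pi).
\]
By Theorem \ref{thm:main}(4), the Hochschild--Serre spectral sequence takes the form
\[
E_2^{a,i}=H^a(F,V^i)\Rightarrow\Ext^{a+i}_{G_d}(P,\pi).
\]
It is concentrated in the columns $a=0,1,2$, so $E_2^{1,i}=E_\infty^{1,i}$. Tate's local Euler characteristic formula \cite[\S II.5.7]{Ser} gives
\[
\dim H^1(F,V^i)=[F:\Q_p]\dim V^i+\dim H^0(F,V^i)+\dim H^2(F,V^i).
\]
Therefore
\[
\dim V^i\leq\dim\Ext_{G_d}^{i+1}(P,\pi).
\]
Since $P$ does not depend on $\pi$, Lemma \ref{lem:bound} gives the desired inequality.

Finally, if $\cJ^j(\pi)=0$ for $j<i$, then $H^i(D_n,\cJ(\pi))=\cJ^i(\pi)^{D_n}$.
\end{proof}

\end{document}
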